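\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{statetheorem}{Theorem}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\YY}{\mathcal{Y}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\st}{\mathsf{t}}
\newcommand{\ST}{\mathrm{ST}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Lim}{Lim}

\title[Unitary matrices and $L$-functions of large degree]{The characteristic polynomial of unitary matrices as the limit of automorphic $L$-functions of large degree}
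\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The characteristic polynomial $\Lambda_X$ of a random unitary matrix is the standard model for an $L$-function near the critical line. Assuming the Generalized Riemann Hypothesis, we prove that the model becomes exact when the degree of the $L$-function is large. We average, with harmonic weights, over cusp forms $\pi$ on $\GL_n$ of conductor $Q=q^n$, and let first $q$ and then $n$ tend to infinity. The function $L(\frac12+z/\log Q,\pi)/L(\frac12,\pi)$ then has the same limiting law as $\Lambda_X(e^{-z/N})/\Lambda_X(1)$. In this limit all correlations of the low-lying zeros are given by the sine kernel, with no restriction on Fourier support, almost all of these zeros are simple, and almost all central values are non-zero. The zeros of $L'(s,\pi)$ are distributed like those of $\Lambda_X'$. The main step is a mean value theorem for Dirichlet polynomials whose length is an arbitrarily large power of the conductor.
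\end{abstract}

\maketitle

\section{Introduction}

Since the work of Montgomery \cite{Mo} and of Keating and Snaith \cite{KeS}, questions about $L$-functions have been studied through the polynomial
\[
\Lambda_X(s)=\det(I-sX^\dagger),
\]
where $X$ is Haar distributed in $U(N)$. For example, Alvarez, Conrey, Rubinstein and Snaith \cite{ACRS} compute moments of $\Lambda_X'$ with a view to its zeros. These are expected to describe the zeros of the derivative of an $L$-function, on which Levinson's method depends. On the matrix side there is a single object behind all such local questions. Chhaibi, Najnudel and Nikeghbali \cite{CNN} proved that, as $N\to\infty$,
\begin{equation}\label{eq:CNN}
\frac{\Lambda_X(e^{-z/N})}{\Lambda_X(1)}\longrightarrow
\Xi(z)=e^{-z/2}\prod_{y}\Big(1-\frac{z}{2\pi i y}\Big)
\end{equation}
in law, for the topology of locally uniform convergence. Here $y$ runs over the sine process of density one, and the product is taken symmetrically. As far as we know, the corresponding statement has not been proved for any family of $L$-functions over a number field, even on the Riemann Hypothesis. In this paper we prove it, on that hypothesis, in the limit of large degree.

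Let $n\ge4$ and let $q$ be prime. Choose any irreducible cuspidal representation $\tau$ of $\GL_n(\mathbb F_q)$ with trivial central character. Compact induction from $\Q_q^\times\GL_n(\Z_q)$ turns $\tau$ into a supercuspidal representation of depth zero. Let $\F=\F_n(q)$ be the set of cuspidal automorphic representations $\pi$ of $\mathrm{PGL}_n$ over $\Q$ which have this component at $q$ and are spherical at every other place. The $L$-functions $L(s,\pi)$ have degree $n$ and conductor $Q$, where
\[
Q=q^n,\qquad\text{and we put}\qquad \LL=\log Q .
\]
We write $\E$ and $\Prob$ for averages over $\F$ with the harmonic weights $w(\pi)$ of the Kuznetsov formula, defined in \eqref{eq:weights}. These have sum one, and they are proportional to $h(\pi_\infty)/L(1,\pi,\mathrm{Ad})$ for a function $h\ge0$ that does not depend on $q$. We write
\[
\Lim x_{n,q}=x\qquad\text{if}\qquad \lim_{n\to\infty}\ \limsup_{q\to\infty}|x_{n,q}-x|=0 ,
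\]
and convergence in law over $\F$ is understood in this sense. GRH means the Riemann Hypothesis for the $L$-functions of all unitary cuspidal representations of $\GL_j$ over $\Q$, $j\ge1$. The Ramanujan conjecture is not assumed.

\begin{statetheorem}[Theorem \ref{thm:main} below]
Assume GRH. Then $\Lim\Prob(L(\frac12,\pi)=0)=0$, and the random entire function
\[
z\mapsto \frac{L(\frac12+z/\LL,\pi)}{L(\frac12,\pi)}
\]
converges in law to $\Xi$.
\end{statetheorem}

In Section \ref{sec:zeros} we deduce the density conjecture of Katz and Sarnak in this limit, together with its analogue for the derivative. For a zero $\frac12+i\gamma$ of $L(s,\pi)$ put $\tilde\gamma=\gamma\LL/2\pi$.

\begin{statetheorem}[Theorem \ref{thm:zeros} below]
Assume GRH.
\begin{enumerate}
\item The points $\tilde\gamma$ converge in law to the sine process. For each $T$, the probability of a multiple zero with $|\tilde\gamma|\le T$ tends to $0$.
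\item If $\phi$ is continuous on $\R^m$ and $\phi(y)\ll\prod(1+|y_i|)^{-3}$, then
\[
\Lim\E\sum_{j_1,\dots,j_m\ \mathrm{distinct}}\phi(\tilde\gamma_{j_1},\dots,\tilde\gamma_{j_m})
=\int_{\R^m}\phi(y)\det_{m\times m}\left[\frac{\sin\pi(y_i-y_l)}{\pi(y_i-y_l)}\right]dy .
\]
\item The points $\LL(\rho'-\frac12)$, where $L'(\rho',\pi)=0$, converge in law to the zeros of $\Xi'$. This is also the limit of the points $N(1-s')$, where $\Lambda_X'(s')=0$.
\end{enumerate}
\end{statetheorem}

Thus the horizontal positions of the zeros of $L'$ are governed by the radial positions of the zeros of $\Lambda_X'$. Also, given $\varepsilon>0$, the weighted proportion of $\pi$ with $L(\frac12,\pi)\neq0$ exceeds $1-\varepsilon$ for each fixed $n\ge n_0(\varepsilon)$ and all large $q$.

Both theorems rest on a mean value theorem in which $n$ is fixed. Let $\lambda(m)$ and $\mu(m)$ be the Dirichlet coefficients of $L(s,\pi)$ and $1/L(s,\pi)$. For functions $g,h$ on $[0,\infty)$ put
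\begin{equation}\label{eq:S}
S(g,h)=\sum_{m,m'\ge1}\frac{\lambda(m)\mu(m')}{\sqrt{mm'}}\int_0^{(\log m')/\LL}g\Big(\frac{\log mm'}{\LL}-t\Big)h(t)\,dt .
\end{equation}

\begin{statetheorem}[Theorem \ref{thm:hooks} below]
Assume GRH. Let $g_i,g_i'\in C_c^\infty([0,1))$ and $h_i,h_i'\in C_c^\infty([0,\infty))$. For every sufficiently large $n$,
\[
\lim_{q\to\infty}\E\,\det_{k\times k}[S(g_i,h_l)]\,\ol{\det_{k'\times k'}[S(g'_i,h'_l)]}
=\mathbf 1_{k=k'}\det\Big[\int g_i\ol{g_l'}\Big]\det\Big[\int h_i\ol{h_l'}\Big].
\]
\end{statetheorem}

The supports of the $h_i$ are unrestricted, so these Dirichlet polynomials may have length $Q^A$ with $A$ as large as we please.

Here is the idea of the proof. The mean square of a Dirichlet polynomial over $\F$ is the squared norm of a Poincar\'e series. We regard this series as a function on lattices, and then it is a sum over lattice vectors. Only the diagonal survives if the vector that contributes is almost always the shortest one. We therefore have to show that a certain random lattice rarely has very short vectors. We count vectors of the dual lattice instead, and this count unfolds to the norm of a Poincar\'e series on a smaller group $\GL_j$. There GRH says that the factors coming from $1/L$ act as almost bounded operators. The factors coming from $L$ are handled by the determinant, which cancels the poles that would otherwise create short vectors. All losses are small powers of $Q$ when $n$ is large. No Kloosterman sum is estimated.

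Earlier results on the local statistics of zeros restrict the Fourier support of the test function. This is so for a single $L$-function in the work of Montgomery \cite{Mo} and of Rudnick and Sarnak \cite{RS}. Katz and Sarnak \cite{KaS} proved unrestricted statements over function fields, with the size of the constant field tending to infinity, and made their conjectures for families over $\Q$. On GRH the one-level density is known with support $(-2,2)$ for holomorphic forms \cite{ILS} and for Dirichlet characters \cite{HR}. With an extra average over the modulus or level, the support has been extended slightly beyond $2$ for Dirichlet characters \cite{DPR}, and to $(-4,4)$ for holomorphic forms \cite{BCL}. The pair correlation of Dirichlet $L$-functions is known on average with support $(-2,2)$, which gives $11/12$ of simple zeros \cite{CLLR}. For $\GL_n$, low-lying zeros were studied with bounded support in \cite{ShT,MT,Ja}. Blomer \cite{Bl} proved a sharp large sieve inequality on $\GL_n$ for lengths up to the conductor.

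The zeros of $\Lambda_X'$ were proposed as a model for those of $\zeta'$ by Mezzadri \cite{Me} and studied further in \cite{DFFHMP}. The related moments are the subject of \cite{ACRS,SW,GMS,Sn}. Sodin \cite{So}, and Najnudel and Nikeghbali \cite{NN}, showed how limit theorems for critical points and for ratios follow once the random matrix conjecture for the zeros is assumed.

Several of our tools are borrowed. The successive Fourier expansions of Section \ref{sec:lattices} are those of Piatetski-Shapiro and Shalika, used as in the Rankin--Selberg method \cite{JS}. The conjugation by powers of $q$ appears in the work of Assing and Blomer \cite{AB}. Schur functions were applied to ratios of characteristic polynomials by Bump and Gamburd \cite{BG}, and Giambelli's formula by Borodin, Olshanski and Strahov \cite{BOS}.

Our results are conditional, they use harmonic weights, and they need $n$ to be large. They say nothing about $\zeta(s)$ itself.

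\section{Poincar\'e series and random lattices}\label{sec:lattices}

Until Section \ref{sec:limit}, $n$ is fixed and $q\to\infty$. Implied constants may depend on $n$, on $\varepsilon$ and on the other fixed parameters, but not on $q$ or $\tau$. A quantity is \emph{polynomially bounded} if it is $O(q^C)$ for some such constant $C$, and \emph{negligible} if it is $O(q^{-C})$ for every $C$. In the expression $q^{O(A^2)}$ the constant in the exponent is absolute. The letter $A$ denotes a fixed positive integer.

\subsection{Hecke polynomials and the weights}

Let $\ba=(a_1,\dots,a_n)$ denote a vector of positive integers prime to $q$ with $a_{i+1}\mid a_i$, and put $|\ba|=a_1\cdots a_n$. Note that $a_i\le|\ba|^{1/i}$. For each prime $p\ne q$ take variables $x_p=(x_{p,1},\dots,x_{p,n})$. Let $s_\ba=\prod_p s_{v_p(\ba)}(x_p)$ be the product of the Schur polynomials attached to the partitions $v_p(\ba)$. A \emph{Hecke polynomial} is a finite sum $B=\sum c(\ba)s_\ba$, and its \emph{length} is the largest $|\ba|$ that occurs. We call $B$ \emph{prime to} $d$ if it does not involve $x_p$ for $p\mid d$. We regard $\lambda(m)$ and $\mu(m)$ as Hecke polynomials, defined by
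\[
\sum\lambda(m)m^{-s}=\prod_{p\ne q}\prod_i(1-x_{p,i}p^{-s})^{-1}=\Big(\sum\mu(m)m^{-s}\Big)^{-1}.
\]

Put $G_j=\GL_j$. For an automorphic representation $\sigma$ of $G_j$, $j\le n$, we obtain $B(\sigma)$ by substituting the Satake parameters of $\sigma$, followed by $n-j$ zeros. Put $\|B\|_\F^2=\E|B(\pi)|^2$. Let $\|B\|_{\ST}$ be the $L^2$ norm of $B$ when the $x_p$ are the eigenvalues of independent Haar distributed elements of $SU(n)$.

We embed $G_j$ in the upper left corner of $G_n$. Let $N_j$ be its upper unipotent subgroup, and $P_j$ the subgroup with last row $(0,\dots,0,1)$. Put $[G_j]=G_j(\Q)\backslash G_j(\A)$. Let $\psi$ be the standard character of $\A/\Q$, and put $\psi(u)=\psi(\sum u_{i,i+1})$ on $N_n(\A)$. Fix a non-zero smooth $\phi_0\ge0$ supported in $[1,2]$. Let $\mathcal W\neq0$ lie in the Whittaker model of the dual of $\tau$, for the character $\psi_q(q^{-1}\sum u_{i,i+1})$ of $N_n(\mathbb F_q)$.

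Write $g\in G_n(\A)$ as $ut\kappa$, where $u\in N_n(\A)$, $\kappa\in O(n)\times G_n(\hat\Z)$, and $t$ is diagonal with $t_{i,\infty}>0$ and $t_{i,p}\in p^\Z$. We define
\[
f_\ba(g)=\psi(u)\,\mathcal W(\kappa_q\bmod q)\prod_{i=1}^n\phi_0(t_{i,\infty})\,a_i^{\,i-(n+1)/2}
\]
if $v_p(t_{i,p})=v_p(q^ia_i)$ for all $i$ and $p$, and $f_\ba(g)=0$ otherwise. These functions have disjoint supports and equal norms on $N_n(\A)\backslash G_n(\A)$. We scale $\mathcal W$ to make the norms equal to one, and put $f_B=\sum c(\ba)f_\ba$.

Let $T_B$ be the Hecke operator which acts on the contragredient of $\sigma$ by the scalar $B(\sigma)$. Shintani's formula \cite{Sh} says that the normalized spherical Whittaker function of $\sigma_p$, at the diagonal matrix attached to a partition, is the corresponding Schur polynomial times the square root of the modulus character. Pairing with these functions shows that
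\begin{equation}\label{eq:shintani}
T_{B'}f_B=f_{B'B}.
\end{equation}
Put $\bar f_B(g)=\int_{\A^\times}f_B(zg)\,d^\times z$. Then $\bar f_\ba$ depends only on $\ba/a_n$, as does the restriction of $s_\ba$ to $\prod_p SU(n)$. Hence $\|\bar f_B\|=\|B\|_\ST\|\bar f_1\|$, and $\|\bar f_1\|\asymp1$. Form the Poincar\'e series
\[
F_B(g)=\sum_{\gamma\in\Q^\times N_n(\Q)\backslash G_n(\Q)}\bar f_B(\gamma g).
\]
Under $G_n(\Z_q)$ it transforms by the dual of $\tau$. It therefore generates a supercuspidal representation at $q$ and is cuspidal. We define
\begin{equation}\label{eq:weights}
w(\pi)=\|\mathrm{pr}_{\tilde\pi}F_1\|^2/\|F_1\|^2 ,
\end{equation}
where $\mathrm{pr}_{\tilde\pi}$ is the projection onto the contragredient of $\pi$. The proof of Lemma \ref{lem:transfer} shows that $\|F_1\|=\|\bar f_1\|$. By \eqref{eq:shintani} we then have
\begin{equation}\label{eq:twonorms}
\|B\|_\F=\|F_B\|/\|\bar f_1\|,\qquad \|B\|_\ST=\|\bar f_B\|/\|\bar f_1\| .
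\end{equation}

\subsection{Chains of lattices}

Let $\Gamma$ be a Euclidean lattice of rank $j$, with covolume $\vol\Gamma$, dual $\Gamma^*$ and successive minima $\mm_1\le\dots\le\mm_j$. Let $\NN(\Gamma,\rho)$ be the number of its vectors of length at most $\rho$. By the theorems of Minkowski and Mahler,
\begin{equation}\label{eq:count}
\NN(\Gamma,\rho)\asymp\prod_{i}\max(1,\rho/\mm_i)\asymp\frac{\rho^j}{\vol\Gamma}\,\NN(\Gamma^*,1/\rho).
\end{equation}
A \emph{chain} is a sequence of lattices $\Gamma_j$ of rank $j$, for $1\le j\le n$, with primitive vectors $v_j\in\Gamma_j$, such that $\Gamma_{j-1}$ is isometric to the projection of $\Gamma_j$ orthogonal to $v_j$. Put $b_j=|v_j|$. Then $\vol\Gamma_j=b_1\cdots b_j$, and $\Gamma_{j-1}^*$ is the set of $y\in\Gamma_j^*$ with $y(v_j)=0$. Counting in the fibres of the projections gives
\begin{equation}\label{eq:fibre}
\NN(\Gamma_{j'},\rho)\le\NN(\Gamma_j,\rho)\prod_{j<i\le j'}(1+2\rho/b_i).
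\end{equation}
Also, a sublattice of $\Gamma_j$ of rank $l$ has covolume at least $b_{i_1}\cdots b_{i_l}$ for some $i_1<\dots<i_l\le j$.

To $h\in G_j(\A)$ we attach the lattice
\[
\Gamma(h)=\{xh_\infty:\ x\in\Q^j,\ xh_{\mathrm{fin}}\in\hat\Z^j\},\qquad \vol\Gamma(h)=|\det h| .
\]
An element $g=ut\kappa$ of $G_n(\A)$ gives a chain. Here $\Gamma_j$ is attached to the upper left $j\times j$ block of $ut$, the vector $v_j$ lies along the last row of that block, and $b_j=|t_j|$. We define $a_j$ by requiring that the finite part of $t_j$ generate $q^ja_j\hat\Z$.

For $0\le j<n$ let $R_j$ be the group generated by $G_j$ and $N_n$, so that $R_0=N_n$ and $R_{n-1}=P_n$. Put
\[
\Phi_j(g)=\sum_{\gamma\in N_j(\Q)\backslash G_j(\Q)}f_B(\gamma g).
\]
We call the isometry class of $(\Gamma_{j+1},v_{j+1})$, together with $(a_i,b_i)_{i>j}$, the \emph{data of level $j$}. These data and $\Phi_j$ are left invariant under $R_j(\Q)$.

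\begin{lemma}\label{lem:measure}
There is a finite measure $\nu_B$ on chains labelled by vectors $\ba$ such that, for each $j$, the distribution of the data of level $j$ is the image of the measure $|\Phi_j|^2dg$ on $R_j(\Q)\backslash G_n(\A)$. It gives the label $\ba$ mass $|c(\ba)|^2$, and almost everywhere
\begin{equation}\label{eq:b}
q^{-i}/a_i\le b_i\le 2q^{-i}/a_i .
\end{equation}
\end{lemma}

\begin{proof}
For $x\in\A^j$ let $\mathsf n(x)\in N_n(\A)$ have $x$ above the diagonal in column $j+1$, and zeros elsewhere off the diagonal. Then
\begin{equation}\label{eq:fourier}
\Phi_j(\mathsf n(x)g)=\sum_{\gamma\in P_j(\Q)\backslash G_j(\Q)}\psi((\gamma x)_j)\,\Phi_{j-1}(\gamma g),
\end{equation}
and the characters of $(\A/\Q)^j$ on the right are distinct. The quantities $\Gamma_j$ and $(a_i,b_i)_{i>j}$ do not depend on $x$. By Parseval's identity they have the same joint distribution under $|\Phi_j|^2dg$ as under $|\Phi_{j-1}|^2dg$. Consecutive levels thus have a common marginal, and we join them along it by disintegration. The last two assertions are read off at level $0$, where $\Phi_0=f_B$.
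\end{proof}

We write $\nu_B(\omega)$ for the integral of $\omega$. If $\omega\ge0$ depends only on the data of one level $j$, then $B\mapsto\nu_B(\omega)^{1/2}$ is a seminorm, because $\Phi_j$ is linear in $B$.

Let $|\pi_\infty|$ be the largest modulus of an archimedean parameter of $\pi$.

\begin{lemma}\label{lem:transfer}
Let $q>8$.
\begin{enumerate}
\item If $B$ has length at most $Q^{1/2}$, then $\|B\|_\F=\|B\|_\ST$. Also $\E|\pi_\infty|^2\ll1$.
\item If $B$ has length at most $Q^A$, and $n/2\le J<n-A$, then
\[
\big|\|B\|_\F-\|B\|_\ST\big|\ll q^{O(A^2)}\mathcal E(B),
\]
where $\mathcal E$ is the seminorm given by
\[
\mathcal E(B)^2=q^{J-n}\,\nu_B\big(\NN(\Gamma_J,q^{-J})\big)+\nu_B(a_{J+1}\ge q/2).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\bar\Phi(g)=\int_{\A^\times}\Phi_{n-1}(zg)\,d^\times z$. By \eqref{eq:fourier} and Parseval's identity, the norm of $\bar\Phi$ on $\A^\times P_n(\Q)\backslash G_n(\A)$ is $\|\bar f_B\|$. We have $F_B(g)=\sum\bar\Phi(\gamma g)$, where $\gamma$ runs over $\Q^\times P_n(\Q)\backslash G_n(\Q)$, that is, over the pairs $\pm v$ of primitive vectors of $\Gamma(g)$. Let $e(g)$ be the number of non-zero terms.

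Call $g$ \emph{good} if $\pm v_n$ are the only shortest non-zero vectors of $\Gamma_n$, and \emph{bad} otherwise. At most one of the points $\gamma g$ is good. So the good terms of $F_B$ have the same norm as the restriction of $\bar\Phi$ to the good set. Cauchy's inequality for the bad terms gives
\begin{equation}\label{eq:bad}
\big|\|F_B\|-\|\bar f_B\|\big|^2\le4\int_{\mathrm{bad}}e\,|\bar\Phi|^2\ll q^A\,\nu_B(e\,\mathbf 1_{\mathrm{bad}}).
\end{equation}
In the last step we used $a_n\le q^A$, which confines $z$ in the definition of $\bar\Phi$ to a set of measure $O(q^A)$.

A vector of $\Gamma_n$ whose image is non-zero in $\Gamma_i$ and zero in $\Gamma_{i-1}$ has length at least $b_i$. In case (1) we have $b_i\ge q^{-i-n/(2i)}\ge q^{1/3-n}>b_n$ for $i<n$. The bad set is then null, and \eqref{eq:twonorms} gives the first claim. The same argument applies after acting on $\bar f_1$ by the Casimir operator, which does not enlarge the support. It bounds the mean square of the Casimir eigenvalue, and this gives the second claim.

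Now consider case (2). On the support of $\Phi_{n-1}$, \eqref{eq:b} shows that
\[
(\vol\Gamma_n)^{1/n}\le2q^{-(n+1)/2},\qquad |v_n|(\vol\Gamma_n)^{-1/n}\le2q^{A-n+(n+1)/2}.
\]
The second bound is invariant under scaling, so it holds for every vector counted by $e$. Hence $e\le\NN(\Gamma_n,\rho)$ with $\rho=4q^{A-n}$. As $a_i\le q^{2A}$ for $i>J$, \eqref{eq:fibre} gives $e\ll q^{O(A^2)}\NN(\Gamma_J,\rho)$.

In a bad chain, either $\Gamma_J$ has a non-zero vector of length at most $b_n\le\rho$, or $b_i\le b_n$ for some $J<i<n$. The latter forces $a_{J+1}\ge a_i\ge q/2$. Thus
\[
e\,\mathbf 1_{\mathrm{bad}}\ll q^{O(A^2)}\big(\NN(\Gamma_J,\rho)-1+\mathbf 1_{a_{J+1}\ge q/2}\big).
\]
Finally $\NN(\Gamma_J,\rho)-1\le2\rho q^{J}\NN(\Gamma_J,q^{-J})$, as one sees by counting on each line through the origin. Insert these bounds in \eqref{eq:bad}.
\end{proof}

\subsection{Unfolding a dual vector}

Let $q\le Y\le 2Q$. We say that a smooth function $\varphi$ of compact support on $[G_j]$ has \emph{complexity $Y$} if the following hold.
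\begin{itemize}
\item It is right invariant under the principal congruence subgroup of $G_j(\hat\Z)$ of some level $R\le Y$.
\item On its support $|\det|^{\pm1}$ is polynomially bounded.
\item Its derivatives of order $m$ on the right are $O_m(q^CY^m)$, with $C$ independent of $m$.
\end{itemize}

Let $1\le j<n$ and $q\le H\le Q$, and let $a\ge1$ and $r\ne0$ be integers. Put $R=|r|aq^{j+1}$ and
\[
\YY_{j,a,r}(H)=\mathbf 1_{a_{j+1}=a}\ \#\{y\in\Gamma_{j+1}^*:\ y(v_{j+1})=r,\ |y|\le H\}.
\]
Since $|r|\le|y|b_{j+1}$, this vanishes $\nu_B$-almost everywhere unless $R\le2H$, which we now assume. Let $\Omega$ be the set of $u\in\A^j$ with $u_{\mathrm{fin}}\in R^{-1}\hat\Z^j$ and $|u_\infty|\le H/R$. It has volume $O(H^j)$.

Let $\mathcal T$ be the set of $\st=\diag(I_j,t_{j+1},\dots,t_n)\kappa$ for which $(t_{j+1},\dots,t_n)$ occurs in the support of some $f_\ba$ with $|\ba|\le Q^A$ and $a_{j+1}=a$. We give $\mathcal T$ the measure coming from the Iwasawa decomposition. Its total mass is polynomially bounded. For $u\in\Omega$ and $\st\in\mathcal T$ put
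\[
\varphi_B(h)=\varphi_B^{u,\st}(h)=|\det h|^{-(n-j)/2}\,\Phi_j(h\,\mathsf n(u)\,\st),\qquad h\in[G_j].
\]
This is a Poincar\'e series on $G_j$, for the character $\psi$ of $N_j$.

\begin{lemma}\label{lem:unfold}
For Hecke polynomials of length at most $Q^A$ the following hold.
\begin{enumerate}
\item For every function $\omega\ge0$ of a lattice,
\[
\nu_B\Big(\frac{\omega(\Gamma_j)\,\YY_{j,a,r}(H)}{\vol\Gamma_j}\Big)\le\int_{\mathcal T}\int_\Omega\int_{[G_j]}\omega(\Gamma(h))\,|\varphi_B(h)|^2\,dh\,du\,d\st .
\]
\item If $B'$ is prime to $R$, then $\varphi_{B'B}=T_{B'}\varphi_B$, where $T_{B'}$ is the Hecke operator of $G_j$.
\item $\int_{\mathcal T}\sup_u\|\varphi_B\|^2\,d\st\le\nu_B(\NN(\Gamma_j,2q^{-j}))$.
\item The function $\varphi_B$ has level $R$ and complexity $2H$. If $\varphi_B(h)\ne0$, then every sublattice of $\Gamma(h)$ of rank $l$ has covolume at least $q^{-jl}/\mathrm{length}(B)$.
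\end{enumerate}
\end{lemma}

\begin{proof}
(1) The unipotent variables in the columns beyond $j+1$ affect neither $|\Phi_j|$ nor the data of level $j$. So we integrate over $g=\mathsf n(x)h\st$, with $\mathsf n(x)h$ taken modulo $P_{j+1}(\Q)$, against $|\det h|^{-(n-j)}dx\,dh\,d\st$. The dual vectors with $y(v_{j+1})=r$ are the archimedean components of the columns
\[
raq^{j+1}\big(h^{-1}(x'-x),\ t_{j+1}^{-1}\big),\qquad x'\in\Q^j,
\]
whose finite part is integral. If such a vector has length at most $H$, then $h^{-1}(x-x')\in\Omega$. The sum over $x'$ unfolds the integral over $x$ to $\A^j$. Now put $x=hu$. Then $\mathsf n(x)h=h\,\mathsf n(u)$ and $dx=\vol(\Gamma_j)\,du$.

(2) We have $f_B(h\,\mathsf n(u)\st)=\psi((hu)_j)f_B(h\st)$. Let $p\nmid R$. Then $t_{j+1},\dots,t_n$ are units at $p$. The phase is trivial at $p$, because $u_p$ and the last row of $h_p$ are integral. After multiplication by $|\det h|^{-(n-j)/2}$, the local function attached to a partition restricts to the corresponding function on $G_j(\Q_p)$ if the partition has at most $j$ parts, and to zero otherwise. Schur polynomials specialize to $j$ variables in the same way. The claim follows from \eqref{eq:shintani} for $G_j$.

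(3) Expand $\varphi_B$ by \eqref{eq:fourier}. The modulus of each term is independent of $u$. A term vanishes unless the last row $x$ of $\gamma$ satisfies $xh_{\mathrm{fin}}\in q^j\hat\Z^j$ and $|xh_\infty|\le2$. So at most $\NN(\Gamma(h),2q^{-j})$ terms are non-zero. Apply Cauchy's inequality and unfold to level $j-1$.

(4) The function $f_B(h\st)$ has level $q$ in $h$. On its support the phase $\psi((hu)_j)$ has level $R$, and its derivatives of order $m$ are $O(H^m)$. The number of non-zero terms of the Poincar\'e series at a point is polynomially bounded, by \eqref{eq:fibre}. If one of them is non-zero, then $\Gamma(h)$ belongs to a chain satisfying \eqref{eq:b}, which gives the last claim.
\end{proof}

\section{Mean values of long Dirichlet polynomials}\label{sec:long}

Fix positive integers $k,A$ and a number $0<\delta\le1/8$, and put $\beta=1-4\delta$. Let $V_i,U_i$ be smooth functions supported in $[-1,1]$. For $k'\le k$ and $d\ge1$ consider
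\begin{align*}
D&=\det_{1\le i,s\le k'}\Big[\sum_{(m,d)=1}\frac{\lambda(m)}{\sqrt m}\,V_i^{(s-1)}\Big(\log\frac m{Y_i}\Big)\Big],\qquad Y_i\le Q^\beta,\\
M&=\prod_{i\le k'}\ \sum_{(m,d)=1}\frac{\mu(m)}{\sqrt m}\,U_i\Big(\log\frac m{Y'_i}\Big).
\end{align*}
We call $D$ a \emph{numerator} and $M$ a \emph{denominator} of modulus $d$. For the purposes of upper bounds we take their lengths to be $\prod(eY_i)$ and $\prod(eY_i')$. A \emph{block} is a product $DM$ of modulus $1$ and length at most $Q^A$. The implied constants below depend on bounds for finitely many derivatives of the $V_i$ and $U_i$.

\begin{theorem}\label{thm:long}
Assume GRH, and let $n\ge n_0(k,A,\delta)$. If $B=\sum c_\iota B_\iota$ is a linear combination of blocks, then
\[
\|B\|_\F=\|B\|_\ST+O\Big(Q^{-\delta/4}\sum|c_\iota|\Big).
\]
\end{theorem}

We shall choose $0<\eta\le\delta/(9A)$ small in terms of $k,A,\delta$, and then $n$ large in terms of $\eta$. Put $Z=Q^\eta$. The exponent in $Z^{O(1)}$ depends only on $k$ and $A$. For large $n$ the factors $q^{O(A^2)}$ are at most $Z$.

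Up to sign, a product of terms $s_\bc$, $\lambda(m)$, $\mu(m)$ is a sum of polynomials $s_\ba$ with non-negative integer coefficients. Setting all $x_{p,i}=1$ bounds the sum of these coefficients by a divisor function. This has two consequences.

First, the coefficients of $D$ and of $DM$ satisfy $c(\ba)\ll q^\varepsilon|\ba|^{-1/2}$. There are $O(q^\varepsilon)$ vectors $\ba$ with a given $a_1\le Q^A$, and $|\ba|\ge a_1a_{J+1}^J$. So for these polynomials
\begin{equation}\label{eq:mass}
\nu_B(1)\ll q^\varepsilon,\qquad \nu_B(a_{J+1}\ge q/2)\ll q^{\varepsilon-J}.
\end{equation}

Second, we can remove primes. Let $d\mid d'$ with $d'\le Q$, and let $\bc$ be composed of primes dividing $d$. In each sum over $m$, take out the part of $m$ composed of primes dividing $d'$. There are $O(q^\varepsilon)$ possibilities for this part, and the determinant is linear in each row. Therefore
\begin{equation}\label{eq:split}
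s_\bc DM=\sum_\iota c_\iota\,s_{\bc_\iota}D_\iota M_\iota,\qquad\sum_\iota|c_\iota|\,|\bc_\iota|^{1/2}\ll q^\varepsilon|\bc|^{1/2}.
\end{equation}
Here $D_\iota$ and $M_\iota$ have modulus $d'$, the vector $\bc_\iota$ is composed of primes dividing $d'$, and the total length does not increase. The same holds with $M$ and $M_\iota$ omitted.

\subsection{The spectrum of $\GL_j$}

Let $\varphi$ have level $R$ and complexity $Y$ on $[G_j]$. Langlands' spectral decomposition gives a positive measure $m_\varphi$ on the set of parameters $\sigma$ such that
\begin{equation}\label{eq:plancherel}
\|T_B\varphi\|^2=\int|B(\sigma)|^2\,dm_\varphi(\sigma)
\end{equation}
for all $B$ prime to $R$. We use the following standard facts.

\begin{enumerate}
\item[(a)] By \cite{MW}, $L(s,\sigma)=\prod_\iota L(s+s_\iota,\sigma_\iota)$. Here the $\sigma_\iota$ are unitary cuspidal representations whose ranks add up to $j$, and the $s_\iota$ are real with $|s_\iota|<j/2$. In particular $L(s,\sigma)$ has at most $j$ poles, counted with multiplicity. This remains true when Euler factors are removed.
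\item[(b)] Residual representations, and the Eisenstein series induced from them, have no Whittaker coefficients. So if $\varphi$ is a Poincar\'e series for $\psi$, then all $s_\iota$ vanish $m_\varphi$-almost everywhere.
\item[(c)] The product of the conductors of the $\sigma_\iota$ is at most $R^j$. Indeed, a fixed vector of level $p^e$ forces depth at most $e-1$, and a discrete series representation of $G_l(\Q_p)$ of that depth has conductor at most $p^{le}$ \cite{LR}.
\item[(d)] The $\sigma$ with an archimedean parameter larger than $Y^2$ contribute negligibly to \eqref{eq:plancherel}, if $B$ has polynomially bounded length and coefficients. This follows by applying the centre of the enveloping algebra to $\varphi$ many times.
\end{enumerate}
The Satake parameters of each $\sigma_\iota$ at $p$ have modulus at most $p^{1/2}$ \cite{JS}.

\subsection{Numerators}

The next lemma says that a numerator does not create vectors much shorter than $Q^{-\beta}$, however many rows it has. This subsection does not use GRH.

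\begin{lemma}\label{lem:support}
In the setting of Lemma \ref{lem:unfold} let $H=Z$, $j>3A$ and $q^j\le Z$. Let $B=s_\bc D$ have length at most $Q^A$, where $D$ is a numerator whose modulus $d$ is divisible by $ra$ and satisfies $dq\le2Z^2$. Put $C=18Ak+3A+1$. Then $\varphi_B(h)$ is negligible whenever
\begin{equation}\label{eq:many}
\NN(\Gamma(h),Q^{-\beta-\delta})>Z^C|\bc| .
\end{equation}
\end{lemma}

\begin{proof}
We may assume that $\varphi_B(h)\ne0$. Let $\mm_i$ be the successive minima of $\Gamma(h)$.

\emph{Step 1: a gap in the minima.} By Lemma \ref{lem:unfold}(4), $\mm_1\cdots\mm_l\gg Z^{-l}Q^{-A}$ for all $l$. Since $\beta-\eta\ge3/8$, at most $3A$ of the minima are at most $Q^{-\beta}$. Let $l'\ge1$ be the number of minima that are at most $Q^{-\beta-\delta}$. Let $l\ge l'$ be the first index with $\mm_{l+1}\ge Z^3\mm_l$. As $Z^{9A}\le Q^\delta$, this index exists, $l\le3A$, and $\mm_l\le Q^{-\beta}$. By \eqref{eq:count} and \eqref{eq:many},
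\begin{equation}\label{eq:small}
\mm_1\cdots\mm_l\ll Q^{-\beta l}Z^{-C}|\bc|^{-1}.
\end{equation}

\emph{Step 2: the constant term.} Take $h$ in a Siegel set. Let $U$ be the unipotent radical of the standard parabolic subgroup with Levi factor $G_{j-l}\times G_l$. Then $h\in U(\R)\diag(h_1,h_2)\kappa$, with $\kappa$ in the maximal compact subgroup and $|\det h_2|\asymp\mm_1\cdots\mm_l$.

The function $x\mapsto\varphi_B(xh)$ on $U(\Q)\backslash U(\A)$ descends to a real torus with periods $R\le2Z$. Conjugation by $h$ contracts the Lie algebra of $U$ by a factor $O(\mm_l/\mm_{l+1})$. So the derivatives of order $m$ of this function are $O(Z^{-2m})$, up to a polynomially bounded factor independent of $m$. Its non-zero Fourier modes are therefore negligible. Thus $\varphi_B(h)$ differs negligibly from its constant term along $U$.

By Lemma \ref{lem:unfold}(2), $\varphi_B=T_D\varphi_0$ with $\varphi_0=\varphi_{s_\bc}$. Normalize constant terms by the square root of the modulus character. Then $T_D$ acts on them as the Hecke operator of $G_{j-l}\times G_l$ obtained by dividing the variables $x_p$ into two groups. Under this division $\lambda$ becomes a Dirichlet convolution. In each row of $D$, fix the integer $m_i$ belonging to $G_{j-l}$, and write out the resulting operator of $G_{j-l}$ as a sum of translations. The constant term of $\varphi_B$ at $h$ becomes a linear combination, with polynomially bounded total weight, of values
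\[
(T_{D'}\varphi')(h_2).
\]
Here $D'$ is the numerator with $Y_i$ replaced by $Y_i/m_i$, and $\varphi'$ is the normalized constant term of $\varphi_0$, regarded as a function on $[G_l]$ with the other variables fixed.

On the support of $\varphi'$, Lemma \ref{lem:unfold}(4) gives $|\det|\ge Z^{-l}|\bc|^{-1}$, as well as a lower bound for the first minimum. We multiply $\varphi'$ by a smooth cutoff in $|\det|$, equal to $1$ on the range that $T_{D'}$ uses. Then $\varphi'$ has compact support and complexity $2Z$.

The value $(T_{D'}\varphi')(h_2)$ involves only points with $|\det|\ll|\det h_2|\prod(Y_i/m_i)$. By \eqref{eq:small} it vanishes unless
\[
\prod_i(Y_i/m_i)\gg Q^{\beta l}Z^{18Ak+1}.
\]
Each factor is at most $Q^\beta$. So at least $l+1$ rows of $D'$ are \emph{long}, by which we mean that $Y_i/m_i\ge Z^{18A}$.

\emph{Step 3: too many long rows.} Let $\sigma$ be a parameter of $G_l$ of level $R$, with archimedean parameters at most $4Z^2$. Put $\tilde V(z)=\int V(x)e^{zx}dx$. Row $i$ of $D'(\sigma)$ is
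\[
\frac1{2\pi i}\int L^{(dq)}(\tfrac12+z,\sigma)\,\tilde V_i(z)\,(Y_i/m_i)^z\,\big(1,-z,\dots,(-z)^{k'-1}\big)\,dz,
\]
taken along a vertical line far to the right. The superscript indicates that the Euler factors at $p\mid dq$ are removed. Move the line to $\Re z=-T$, with $T$ large. By (a), (c) and the functional equation, the $L$-function is $O\big((Z^5|z|)^{l(T+l)}\big)$ there. For a long row $Y_i/m_i\ge Z^{6l}$, so the new integral is negligible.

There are at most $l$ poles, counted with multiplicity. Their residues therefore lie in a subspace of $\C^{k'}$ of dimension at most $l$, which does not depend on $i$. Thus $l+1$ rows are negligibly close to this subspace. All entries are polynomially bounded, so $D'(\sigma)$ is negligible.

By \eqref{eq:plancherel} and (d), $T_{D'}\varphi'$ and each of its derivatives are negligible in $L^2$. Sobolev's inequality at $h_2$ loses only a polynomially bounded factor, and the lemma follows.
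\end{proof}

\begin{lemma}\label{lem:num}
Let $B=s_\bc D$ have length at most $Q^A$, where $D$ is a numerator of modulus $d\le Z$ and $\bc$ is composed of primes dividing $d$. If $(1-2\delta)n\le j'\le n$, then
\[
\nu_B\big(\NN(\Gamma_{j'},2q^{-j'})\big)\ll Z^{O(1)}|\bc| .
\]
\end{lemma}

\begin{proof}
Put $j_0=\lceil4A/\eta\rceil$. In almost every chain the lattice $\Gamma_{2j_0}^*$ has covolume at most $Q^Aq^{j_0(2j_0+1)}$. Its non-zero vectors have length at least $\min_i b_i^{-1}\ge1$. By Minkowski's theorem it has $j_0+1$ independent vectors of length $O(Q^{A/j_0}q^{2j_0+1})$, which is at most $Z$ when $n$ is large. One of them lies outside $\Gamma_{j_0}^*$. Hence $\YY_{j,a,r}(Z)\ge1$ for some triple $(j,a,r)$ with $j_0\le j<2j_0$ and $|r|aq^{j+1}\le2Z$. There are $O(Z^2)$ such triples.

We have $a_i\le Z$ for $i>j_0$, and $a_i\le q^{2A}$ for $i>n/2$. Also $j'\ge3n/4$ and $2q^{-j'}\le Q^{-\beta-\delta}$. So \eqref{eq:fibre} gives
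\[
\NN(\Gamma_{j'},2q^{-j'})\ll q^{O(A^2)}\NN(\Gamma_j,Q^{-\beta-\delta}).
\]
It therefore suffices to bound $\nu_B(\omega)$ for a fixed triple, where
\[
\omega=\mathbf 1_{\YY_{j,a,r}(Z)\ge1}\ \NN(\Gamma_j,Q^{-\beta-\delta}).
\]
This function depends only on the data of level $j$, and it is polynomially bounded.

Apply \eqref{eq:split} with $d'=d|r|a$, and let $B_\iota=s_{\bc_\iota}D_\iota$. By Lemmas \ref{lem:unfold}(1) and \ref{lem:support}, the set where $\omega>Z^C|\bc_\iota|$ has negligible $\nu_{B_\iota}$-measure. The total mass of $\nu_{B_\iota}$ equals that of $\nu_{D_\iota}$, which is $O(q^\varepsilon)$. Hence $\nu_{B_\iota}(\omega)\ll q^\varepsilon Z^C|\bc_\iota|$. The lemma follows from \eqref{eq:split} and the triangle inequality.
\end{proof}

\subsection{Denominators}

\begin{lemma}\label{lem:den}
Assume GRH. Let $\varphi$ be a Poincar\'e series for $\psi$ on $G_j$, of complexity $2Q$. Let $M$ be a denominator of modulus $d\le Q$ and length at most $Q^A$, which is prime to the level of $\varphi$. Then $\|T_M\varphi\|\ll q^\varepsilon\|\varphi\|$, up to a negligible error.
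\end{lemma}

\begin{proof}
By (b), (c) and (d) we need only consider those $\sigma$ for which $L(s,\sigma)$ is a product of unitary cuspidal $L$-functions with polynomially bounded analytic conductors. On GRH we have Littlewood's bound
\[
1/L(s,\sigma)\ll(q(1+|s|))^\varepsilon\qquad(\Re s\ge\tfrac12+\varepsilon).
\]
Its proof, by the Borel--Carath\'eodory and three circles theorems \cite[\S14.2]{Ti}, needs only polynomial growth and the absolute convergence of the Euler product for $\Re s>3/2$. In the same half-plane the Euler factors at $p\mid dq$ have product $O(q^\varepsilon)$. Mellin inversion gives $M(\sigma)\ll q^\varepsilon$, and we conclude by \eqref{eq:plancherel}.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{thm:long}}]
Put $J=\lfloor(1-\delta)n\rfloor$ and $H=q^J$. We claim that every block $B=DM$ satisfies
\begin{equation}\label{eq:key}
\nu_B\big(\NN(\Gamma_J,1/H)\big)\ll Z^{O(1)}.
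\end{equation}
Together with \eqref{eq:mass} this gives $\mathcal E(B)^2\ll Q^{-\delta}Z^{O(1)}$. Since $\mathcal E$ is a seminorm, the theorem then follows from Lemma \ref{lem:transfer}(2) on taking $\eta$ small.

To prove the claim, we use \eqref{eq:count} in the form
\[
\NN(\Gamma_J,1/H)\ll\NN(\Gamma_J^*,H)\prod_{i\le J}(Hb_i)^{-1},\qquad (Hb_i)^{-1}\le q^{i-J}a_i .
\]
Let $\Delta=\lceil\sqrt{2An}\,\rceil+1$ and $j_1=J-\Delta$. For large $n$ we have $j_1\ge(1-2\delta)n$ and $q^\Delta\le Z$. By \eqref{eq:count} and \eqref{eq:fibre}, the dual vectors lying in $\Gamma_{j_1}^*$ contribute
\[
\ll\NN(\Gamma_{j_1},1/H)\prod_{j_1<i\le J}q^{i-J}a_i\ll|\ba|\,q^{-\Delta(\Delta-1)/2}\le1 .
\]
Every other dual vector lies in $\Gamma_{j+1}^*\setminus\Gamma_j^*$ for some $j_1\le j<J$. Since $a_i\le q^{2A}$ in this range, we obtain
\[
\NN(\Gamma_J,1/H)\ll1+q^{O(A^2)}\sum_{j_1\le j<J}\ \sum_{0<|r|a\le q^\Delta}\frac{\YY_{j,a,r}(H)}{H^j\vol\Gamma_j}.
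\]
There are $O(Z^2)$ terms. By Lemma \ref{lem:unfold}(1), the integral of each against $\nu_B$ is
\begin{equation}\label{eq:oneterm}
\ll\int_{\mathcal T}\sup_{u}\|\varphi_B\|^2\,d\st .
\end{equation}
Apply \eqref{eq:split} with $d'=|r|a\le Z$, and put $B_\iota=s_{\bc_\iota}D_\iota$. By Lemma \ref{lem:unfold}(2),
\[
\varphi_B=\sum_\iota c_\iota\,T_{M_\iota}\varphi_{B_\iota}.
\]
Now use Lemma \ref{lem:den}, then Lemma \ref{lem:unfold}(3), and then Lemma \ref{lem:num}. Up to a negligible error, the square root of \eqref{eq:oneterm} is
\[
\ll q^\varepsilon\sum_\iota|c_\iota|\,\nu_{B_\iota}\big(\NN(\Gamma_j,2q^{-j})\big)^{1/2}\ll Z^{O(1)}\sum_\iota|c_\iota|\,|\bc_\iota|^{1/2}\ll Z^{O(1)} .
\]
This proves \eqref{eq:key}.
\end{proof}

\section{A determinantal formula for the mean values}\label{sec:hooks}

Put $\xi(z)=L(\frac12+z/\LL,\pi)$. If we take $g(x)=e^{-zx}$ and $h(x)=e^{-wx}$ in \eqref{eq:S}, with $\Re z$ and $\Re w$ large, the result is
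\[
S[z,w]=\frac{\xi(z)/\xi(w)-1}{z-w}.
\]
For any smooth extension of $g$ to $\R$ put $\tilde g(z)=\int g(x)e^{zx}dx$. By linearity,
\begin{equation}\label{eq:Smellin}
S(g,h)=\frac1{(2\pi i)^2}\iint S[z,w]\,\tilde g(z)\tilde h(w)\,dz\,dw ,
\end{equation}
along vertical lines far to the right.

We first describe the matrix analogue. In the ring of symmetric functions let $e_b$ be the elementary functions, and let $s_{(a|b)}$ be the Schur function of the hook with arm $a$ and leg $b$. Put
\[
\xi_N(z)=\sum_{b\ge0}(-1)^be_b\,e^{-bz/N},\qquad S_N(g,h)=\frac1N\sum_{a,b\ge0}(-1)^bg\Big(\frac bN\Big)h\Big(\frac aN\Big)s_{(a|b)} .
\]
At the eigenvalues of $X^\dagger$ we have $\xi_N(z)=\Lambda_X(e^{-z/N})$. We use two classical identities \cite[\S I.3]{Ma}. The generating function for hooks shows that the value of $S_N$ at the exponentials above is
\[
S_N[z,w]=\frac{\xi_N(z)/\xi_N(w)-1}{N(e^{-w/N}-e^{-z/N})}.
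\]
Giambelli's formula says that $\det[s_{(a_i|b_l)}]$ is the Schur function with Frobenius coordinates $(a_1,\dots,a_k\,|\,b_1,\dots,b_k)$. Give the ring the inner product in which the Schur functions are orthonormal. Then the Cauchy--Binet formula gives
\begin{multline}\label{eq:fock}
\Big\langle\det_{k\times k}[S_N(g_i,h_l)],\ \det_{k'\times k'}[S_N(g'_i,h'_l)]\Big\rangle\\
=\mathbf 1_{k=k'}\det\Big[\frac1N\sum_{b\ge0}(g_i\ol{g'_l})\Big(\frac bN\Big)\Big]\det\Big[\frac1N\sum_{a\ge0}(h_i\ol{h'_l})\Big(\frac aN\Big)\Big].
\end{multline}
On $U(N)$ the Schur functions with at most $N$ parts are orthonormal, and the others vanish. So \eqref{eq:fock} also holds for the average over $U(N)$, provided that $b$ is restricted to $b<N$.

\begin{theorem}\label{thm:hooks}
Assume GRH. Let $k,k'\ge0$, let $g_i,g_i'\in C_c^\infty([0,1))$, and let $h_i,h_i'\in C_c^\infty([0,\infty))$. For every sufficiently large $n$,
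\[
\lim_{q\to\infty}\E\,\det_{k\times k}[S(g_i,h_l)]\,\ol{\det_{k'\times k'}[S(g'_i,h'_l)]}
=\mathbf 1_{k=k'}\det\Big[\int g_i\ol{g_l'}\Big]\det\Big[\int h_i\ol{h_l'}\Big].
\]
\end{theorem}

\begin{proof}[{\bf Proof of Theorem \ref{thm:hooks}}]
Extend all the functions to elements of $C_c^\infty(\R)$. Choose $\delta\le1/8$ so that the $g_i$ and $g_i'$ vanish beyond $1-5\delta$.

We first express the determinants in terms of blocks. Take $\Re z>\Re w$ in \eqref{eq:Smellin}. Then $S(g,h)$ differs by a constant, independent of $q$, from the integral $S^+(g,h)$ with kernel $\xi(z)/(\xi(w)(z-w))$. So it suffices to treat the minors of $[S^+(g_i,h_l)]$. Write $\mathrm{Van}$ for the Vandermonde product. Cauchy's formula is
\[
\det\Big[\frac1{z_i-w_l}\Big]=\pm\frac{\mathrm{Van}(z)\,\mathrm{Van}(w)}{\prod_{i,l}(z_i-w_l)}.
\]
It shows that
\[
\det[S^+(g_i,h_l)]=\sum_{\mathbf m,\mathbf m'}\prod_i\frac{\lambda(m_i)\mu(m_i')}{\sqrt{m_im_i'}}\ \big(\mathrm{Van}(\partial_x)G\big)\Big(\frac{\log\mathbf m}\LL,\frac{\log\mathbf m'}\LL\Big),
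\]
where
\[
G(x,y)=\pm\mathrm{Van}(\partial_y)\int_{(0,\infty)^{k^2}}\prod_ig_i\Big(x_i+\sum_lt_{il}\Big)\prod_lh_l\Big(y_l-\sum_it_{il}\Big)\,dt .
\]
The function $G$ is smooth, and it vanishes if some $x_i>1-5\delta$. Its support meets the region where all $x_i\ge-1$ in a compact set.

Apply a smooth partition of unity to $G$, at unit scale in the variables $\log m_i$ and $\log m_i'$, and separate the variables in each piece by a Fourier series. Since $\mathrm{Van}(\partial)\prod V_i=\det[V_i^{(s-1)}]$, each resulting term is a block, for a suitable $A$. The Fourier coefficients decay rapidly, and the total weight is $\LL^{O(1)}$. By Theorem \ref{thm:long} and polarization, it is therefore enough to prove the formula with the inner product $\langle\cdot,\cdot\rangle_\ST$ in place of $\E$.

For this we use \eqref{eq:Smellin}. Multiplying out the Euler product gives
\[
\Big\langle\prod_i\frac{\xi(z_i)}{\xi(w_i)},\ \prod_l\frac{\xi(\ol{z_l'})}{\xi(\ol{w_l'})}\Big\rangle_\ST
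=\mathcal A\prod_{i,l}\frac{\zeta(1+\frac{z_i+z_l'}\LL)\,\zeta(1+\frac{w_i+w_l'}\LL)}{\zeta(1+\frac{z_i+w_l'}\LL)\,\zeta(1+\frac{w_i+z_l'}\LL)},
\]
with absolute convergence when all real parts are positive. Here $\mathcal A$ is an Euler product. Its factor at $q$ is $1+O(1/q)$. Its other factors are $1+O(p^{-3/2})$, and they equal $1$ when all the variables vanish. Hence $\mathcal A$ is bounded and tends to $1$ pointwise. On the lines $\Re z=\Re z'=2$ and $\Re w=\Re w'=1$, the right side is bounded by a fixed power of the variables, uniformly in $q$. It tends to
\begin{equation}\label{eq:kernel}
\prod_{i,l}\frac{(z_i+w_l')(w_i+z_l')}{(z_i+z_l')(w_i+w_l')} .
\end{equation}
In the ring of symmetric functions, Cauchy's identity gives the same formula for $\xi_N$, with $\mathcal A=1$ and with $(1-e^{-x/N})^{-1}$ in place of $\zeta(1+x/\LL)$. This also tends to \eqref{eq:kernel}, with the same kind of bound. By dominated convergence, the limit we want equals the limit of \eqref{eq:fock} as $N\to\infty$.
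\end{proof}

\section{Convergence to the random matrix limit}\label{sec:limit}

We assume GRH from now on. In this section implied constants do not depend on $n$ unless this is indicated, and $q$ is large in terms of $n$. We write $\ol{\lim}$ for $\limsup_{n\to\infty}\limsup_{q\to\infty}$.

By \cite{LRS}, the poles of the gamma factor $L_\infty(s,\pi)$ have real part at most $\frac12-\frac1{n^2+1}$. Hence
\begin{equation}\label{eq:gamma}
\frac{L_\infty'}{L_\infty}(s,\pi)\ll_n\log(2+|\pi_\infty|+|s|)\qquad\Big(\Re s\ge\frac12-\frac1{2n^2+2}\Big).
\end{equation}
Let $L^*(s,\pi)=Q^{s/2}L_\infty(s,\pi)L(s,\pi)$. Then $|L^*(\frac12+x+it,\pi)|$ is even in $x$, and on GRH it increases with $|x|$.

\subsection{Growth of $\xi$}

The first lemma uses only short Dirichlet polynomials.

\begin{lemma}\label{lem:growth}
For each $x\ge16$ there is a random variable $K_x$ with $\E K_x^2\ll1$ such that
\[
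|\log\xi(w)-\log\xi(x)|\le K_x|w/x|^{2/3}\qquad(\Re w\ge x).
\]
Moreover $\E|\log\xi(x)-\log\xi(16)|^2\ll\log x$, and for every $m$
\[
\limsup_{q\to\infty}\ \E\Big(\sum_\gamma\frac1{1+\tilde\gamma^2}\Big)^{m}\ll_m1 .
\]
\end{lemma}

\begin{proof}
Let $0<\theta\le1/4$ and $w=x+it$ with $x>0$. Put $\Sigma(w)=x\sum|w-z|^{-2}$, where $z$ runs over all zeros of $\xi$, including the trivial ones. Selberg's identity \cite[Theorem 14.20]{Ti}, whose proof applies unchanged to $L(s,\pi)$, gives
\[
\Big|\frac{\xi'}\xi(w)+\Pi_\theta(w)\Big|\le\frac{2e^{-\theta x}}{\theta x}\Sigma(w),\qquad
\Pi_\theta(w)=\frac1\LL\sum_{p\ne q}\sum_{e\ge1}\frac{c_\theta(p^e)\log p}{p^{e(1/2+w/\LL)}}\sum_ix_{p,i}^e .
\]
Here $0\le c_\theta\le1$, and $c_\theta$ vanishes beyond $Q^{2\theta}$. By the Hadamard product and \eqref{eq:gamma},
\[
\Sigma(w)\le\Re\frac{\xi'}\xi(w)+E(w),\qquad E(w)=1+\log(2+|w|)+\frac{C_n}\LL\log(2+|\pi_\infty|).
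\]
By Lemma \ref{lem:transfer}(1), each $L^p$ norm of $E(w)$ with $p<\infty$ is $O(\log(2+|w|))$ for large $q$. For $x\ge2/\theta$ the two inequalities combine to give
\begin{equation}\label{eq:selberg}
\Sigma\le2(|\Pi_\theta|+E),\qquad \xi'/\xi=-\Pi_\theta+O\big(e^{-\theta x}(|\Pi_\theta|+E)\big).
\end{equation}

Take $\theta=1/4$. By Lemma \ref{lem:transfer}(1), mean squares of $\Pi_\theta$ may be computed on $\prod_p SU(n)$. There $\sum_ix_{p,i}^e$ has mean square at most $e$, and it has mean zero for $e=1,2$. It follows that $\|\Pi_\theta(w)\|_\F\ll1/x$, and that
\[
\Big\|\int_{16}^x\Pi_\theta(y)\,dy\Big\|_\F^2\ll1+\sum_p\frac{(p^{-16/\LL}-p^{-x/\LL})^2}p\ll\log x .
\]
With \eqref{eq:selberg} this proves the second claim.

For the first claim put $W(w)=x\,(\xi'/\xi)(xw)$. We have shown that $\|W(w)\|_\F\ll\log(2+|w|)/\Re w$ for $\Re w\ge1/2$. So the area integral
\[
K^2=\iint_{\Re w\ge1/2}|W(w)|^2|w|^{-5/4}
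\]
has bounded mean. By the mean value property, $W(w)\ll K|w|^{5/8}/\Re w$ for $\Re w\ge1$. Now integrate $W$ along the segments joining $1$, $2|w|$, $2|w|+i\Im w$ and $w$.

For the last claim take $\theta=1/(4m)$ and $w=2/\theta$ in \eqref{eq:selberg}. The polynomial $\Pi_\theta^m$ has length at most $Q^{1/2}$, so $\E|\Pi_\theta|^{2m}$ may be computed on $\prod_p SU(n)$. There $\Pi_\theta$ is a sum of independent terms of size $O_n(1/\LL)$, with bounded total mean and variance. Its moments are therefore $O_m(1)$.
\end{proof}

\subsection{Removing the cutoffs}

Fix a smooth $\chi\ge0$ supported in $[1,2]$, with integral one, such that $\tilde\chi(x+it)\ll e^{2|x|-|t|^{3/4}}$. A suitable bump function of Gevrey class has this property. For $\alpha\in\C$ and $\Re\gamma>17$ put
\[
g_{\alpha,\delta}(x)=e^{-\alpha x}\int_{-\infty}^{(1-x)/\delta}\chi,\qquad h_{\gamma,T}(x)=e^{-\gamma x}\int_{x-T}^\infty\chi .
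\]
Their restrictions to $[0,\infty)$ are admissible in Theorem \ref{thm:hooks}. As $\delta\to0$ and $T\to\infty$ they tend in $L^2(0,\infty)$ to $e^{-\alpha x}\mathbf 1_{x<1}$ and $e^{-\gamma x}$.

\begin{lemma}\label{lem:approx}
For every $\varepsilon>0$,
\[
\lim_{\delta\to0}\ \limsup_{T\to\infty}\ \ol{\lim}\ \Prob\big(|S(g_{\alpha,\delta},h_{\gamma,T})-S[\alpha,\gamma]|>\varepsilon\big)=0 .
\]
\end{lemma}

\begin{proof}
In \eqref{eq:Smellin} we have
\[
\tilde g(z)=\frac{e^{z-\alpha}\,\tilde\chi(\delta(\alpha-z))}{z-\alpha},\qquad\tilde h(w)=\frac{e^{T(w-\gamma)}\,\tilde\chi(w-\gamma)}{w-\gamma}.
\]
On GRH the function $S[z,w]$ is holomorphic for $\Re w>0$, with polynomial growth in vertical strips. Take $\Re z=17+|\alpha|$, and move $w$ to the line $\Re w=16$. By Lemma \ref{lem:growth}, the new integral is at most $e^{-T}$ times a quantity depending only on $K_{16}$, $\alpha$, $\gamma$ and $\delta$. So it tends to zero in probability as $T\to\infty$.

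The residue at $w=\gamma$ is $\frac1{2\pi i}\int S[z,\gamma]\tilde g(z)\,dz$. We move this line to $z=(-1+it)/\delta$, and collect the residue $S[\alpha,\gamma]$. By the functional equation and \eqref{eq:gamma}, with probability tending to one we have
\[
|\xi(z)|\le2(1+|t|)\,e^{1/\delta}\,|\xi((1+it)/\delta)|\qquad\text{for all }t .
\]
The factor $e^{1/\delta}$ is cancelled by the factor $e^{z}$ in $\tilde g(z)$. The two denominators and the element $dz$ together give a factor $O(\delta)$. By Lemma \ref{lem:growth}, the new integral is therefore at most
\[
\delta\,\big(1+|\xi(1/\delta)/\xi(16)|\big)\,\Psi(K_{16}+K_{1/\delta}),
\]
where $\Psi$ is an increasing function depending only on $\alpha$ and $\gamma$. The same lemma shows that $|\xi(1/\delta)/\xi(16)|\le\delta^{-1/2}$ with probability $1-O(1/\log(1/\delta))$. This completes the proof.
\end{proof}

\subsection{Identifying the limit}

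\begin{theorem}\label{thm:main}
Assume GRH. Then $\Lim\Prob(L(\frac12,\pi)=0)=0$, and the random entire function $L(\frac12+z/\LL,\pi)/L(\frac12,\pi)$ converges in law to $\Xi$.
\end{theorem}

\begin{proof}[{\bf Proof of Theorem \ref{thm:main}}]
Let $\mathcal X$ be the space of entire functions $F$ with $F(16)=1$ and with no zeros in $\Re z>0$. By Hurwitz's theorem it is closed under locally uniform limits, so it is a Polish space.

Lemma \ref{lem:growth} bounds $\xi/\xi(16)$ in probability on compact subsets of $\Re z\ge16$. The symmetry and monotonicity of $|L^*|$, together with \eqref{eq:gamma}, extend the bound to all compact sets. Hence for each $n$ the laws of $\xi/\xi(16)$ are tight as $q\to\infty$, and their limit points are tight uniformly in $n$. Let $\nu$ be any limit of such limit points along a sequence $n\to\infty$. We shall show that $\nu$ is the law of $\Xi/\Xi(16)$. The theorem then follows, since $\Xi(0)\neq0$. Note that $\nu$-almost surely
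\begin{equation}\label{eq:fe}
|F(-\bar z)|=e^{\Re z}|F(z)| ,
\end{equation}
and that $\xi_N$ and $\Xi$ satisfy the same identity.

Let $G$ be a polynomial in finitely many ratios $F(\alpha)/F(\gamma)$, with $\alpha\in\C$ and $\Re\gamma>17$. We claim that
\begin{equation}\label{eq:ineq}
\int|G|^2\,d\nu\le\limsup_{N\to\infty}\int_{U(N)}|G(\xi_N)|^2\,dX .
\end{equation}

Suppose first that within each monomial all the parameters are distinct. We have
\begin{equation}\label{eq:cauchy}
\prod_i\frac{\xi(\alpha_i)}{\xi(\gamma_i)}=\det\Big[\frac1{\alpha_i-\gamma_l}+S[\alpha_i,\gamma_l]\Big]\Big/\det\Big[\frac1{\alpha_i-\gamma_l}\Big].
\end{equation}
So $G(\xi)$ is a linear combination of minors of matrices $[S[\alpha_i,\gamma_l]]$. The same holds for $G(\xi_N)$ and $S_N$, with coefficients that converge to the same values. By \eqref{eq:fock} for $U(N)$, the right side of \eqref{eq:ineq} is then given by the formula of Theorem \ref{thm:hooks}, evaluated at the functions $e^{-\alpha x}\mathbf 1_{x<1}$ and $e^{-\gamma x}$.

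Let $G_{\delta,T}$ be the same combination of minors, with $S(g_{\alpha,\delta},h_{\gamma,T})$ in place of $S[\alpha,\gamma]$. For each $C>0$, Lemma \ref{lem:approx} gives
\[
\int\min(|G|^2,C)\,d\nu\le\limsup_{\delta\to0}\ \limsup_{T\to\infty}\ \ol{\lim}\ \E|G_{\delta,T}|^2 .
\]
By Theorem \ref{thm:hooks} the last expression equals the right side of \eqref{eq:ineq}. Letting $C\to\infty$ proves the claim in this case.

In general, a monomial $\prod\xi_N(\alpha_i)/\xi_N(\gamma_i)$ is a holomorphic function of its parameters with values in $L^2(U(N))$. Take a product of small circles of different radii around the given parameters. On it the parameters are distinct, so the monomial is bounded uniformly in large $N$, by \eqref{eq:fock} and the analogue of \eqref{eq:cauchy}. By Cauchy's integral formula it is continuous at the centre, uniformly in $N$. We now perturb the parameters and use Fatou's lemma on the left side. This proves \eqref{eq:ineq}.

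Finally we turn this inequality into an identity. For $\Re\gamma>17$ put
\[
\Theta_\gamma(F)=e^{-\Re\gamma}F(-\bar\gamma)/F(\gamma).
\]
By \eqref{eq:fe} it has modulus one. Let $\nu'$ and $\nu''$ be the laws of $(\Theta_{\gamma_1},\dots,\Theta_{\gamma_m})$ on the torus, under $\nu$ and under the law of $\Xi$ respectively. By \eqref{eq:ineq} and \eqref{eq:CNN},
\[
\int|G|^2d\nu'\le\int|G|^2d\nu''
\]
for every polynomial $G$. Multiplication by a monomial does not change $|G|$. So this holds for all trigonometric polynomials, and hence for all continuous $G$. Thus $\nu'\le\nu''$. Both are probability measures, so $\nu'=\nu''$.

Let $\gamma$ run over a countable dense subset of $\Re\gamma>17$. The values $\Theta_\gamma(F)$ determine $F\in\mathcal X$. Indeed, if $F_1$ and $F_2$ give the same values, then $(F_1/F_2)(-\bar\gamma)=(F_1/F_2)(\gamma)$. One side is antiholomorphic and the other holomorphic, so $F_1/F_2$ is constant, and it equals $1$ at $16$. An injective Borel map between Polish spaces is injective on probability measures. Therefore $\nu$ is the law of $\Xi/\Xi(16)$.
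\end{proof}

\section{Distribution of the zeros of $L(s,\pi)$ and $L'(s,\pi)$}\label{sec:zeros}

Point processes are given the vague topology, and zeros are listed with multiplicity.

\begin{theorem}\label{thm:zeros}
Assume GRH.
\begin{enumerate}
\item The points $\tilde\gamma$ converge in law to the sine process. For each $T$, the probability of a multiple zero with $|\tilde\gamma|\le T$ tends to $0$.
\item If $\phi$ is continuous on $\R^m$ and $\phi(y)\ll\prod(1+|y_i|)^{-3}$, then
\[
\Lim\E\sum_{j_1,\dots,j_m\ \mathrm{distinct}}\phi(\tilde\gamma_{j_1},\dots,\tilde\gamma_{j_m})
=\int_{\R^m}\phi(y)\det_{m\times m}\left[\frac{\sin\pi(y_i-y_l)}{\pi(y_i-y_l)}\right]dy .
\]
\item The points $\LL(\rho'-\frac12)$, where $L'(\rho',\pi)=0$, converge in law to the zeros of $\Xi'$. This is also the limit of the points $N(1-s')$, where $\Lambda_X'(s')=0$.
\end{enumerate}
\end{theorem}

\begin{proof}[{\bf Proof of Theorem \ref{thm:zeros}}]
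By Hurwitz's theorem, the zeros of a non-constant entire function, and those of its derivative, depend continuously on the function. The trivial zeros of $\xi$ leave every compact set as $q\to\infty$. So Theorem \ref{thm:main} gives the convergence in (1) and (3). In the same way \eqref{eq:CNN} gives the statement about $\Lambda_X'$, because $N(1-e^{-z/N})\to z$ locally uniformly. The functions with a multiple zero in a given compact set form a closed set, and the zeros of $\Xi$ are almost surely simple. This proves the rest of (1).

For (2), the terms with some $|\tilde\gamma_{j_i}|>T$ contribute
\[
\ll\frac1T\Big(\sum_\gamma\frac1{1+\tilde\gamma^2}\Big)^m .
\]
By the last claim of Lemma \ref{lem:growth} we may therefore assume that $\phi$ has compact support. The sum then converges in law by (1), and its second moment is bounded by the same lemma. Hence its mean converges to the corresponding mean for the sine process, which is the stated integral.
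\end{proof}

\end{document}
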